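\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\ps}[2]{\langle #1,#2\rangle}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\pre}{\noindent{\bf Proof : }}
\newcommand{\carre}{\hfill$\square$\par\vspace{0.3cm}}
\newcommand{\defi}{\vspace{0.3cm}\noindent{\bf Definition }}
\newcommand{\rem}{\vspace{0.3cm}\noindent{\bf Remark : }}

\begin{document}
\begin{center}
{\large\bf Fixed points of finite groups\\
in almost spherical CAT(1) spaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{1cm}
{\bf Introduction}

Let $\Gamma$ be a group acting by isometries on a non empty complete
CAT(1) space $X$. We truncate the distance $d$ of $X$ at $\pi$, and we call
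two points {\it opposite} if their distance is $\pi$. If a point of $X$ has
no opposite, the geodesics issued from it contract $X$. The {\it centre
problem} asks whether $\Gamma$ then fixes a point. When $X$ is a closed
convex subset of a round sphere and $\Gamma$ is finite, the answer is
elementary: if $x$ has no opposite, the vector
\begin{equation}\label{orbsum}
\sum_{\gamma\in\Gamma}\gamma x
\end{equation}
is not zero, and its direction is a fixed point.

For closed convex subsets of spherical buildings, a positive answer is the
strong form of J.~Tits' centre conjecture. It comes from the study of
unstable points in Geometric Invariant Theory (see \cite{GIT}, \cite{Ke} and
\cite{BMR}), and B.~Kleiner and B.~Leeb raised a metric version of it in
\cite{KL}. The case of subcomplexes of thick buildings is a theorem of
B.~M\"uhlherr and J.~Tits \cite{MT}, B.~Leeb and C.~Ramos-Cuevas \cite{LR}
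and C.~Ramos-Cuevas \cite{Ra}. A.~Balser and A.~Lytchak treated in \cite{BL}
the convex subsets of dimension at most two. They also found a fixed point in
every CAT(1) space of finite dimension and of radius at most $\pi/2$.

For finite groups, one may try to use contractibility alone. This succeeds
for $p$-groups acting on complexes of finite dimension, by Smith theory, and
for all finite groups acting on complexes of dimension two, by a recent
theorem of I.~Sadofschi Costa (see \cite{SC}). It cannot succeed in general:
E.~Floyd and R.~Richardson, and then R.~Oliver, constructed actions of finite
groups on disks without fixed point (see \cite{FR}, \cite{Ol}).

These results leave aside even the small perturbations of the round case.
In large dimension, such a perturbation can have radius greater than $\pi/2$,
and the analogue of the vector (\ref{orbsum}) can be zero (see
Section~\ref{secex}). In this paper we solve the centre problem for finite
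groups in a neighbourhood of the round case whose size depends neither on
the group nor on the dimension.

Let $0<\delta\leq 1$. We say that $X$ is {\it $\delta$-spherical} if, for any
four points $x_1,\dots,x_4$ of $X$, there exist unit vectors
$v_1,\dots,v_4$ of $\RR^4$ such that
$$
|\cos d(x_i,x_l)-\ps{v_i}{v_l}|\leq\delta\qquad(1\leq i,l\leq 4).
$$
This condition does not see the small scales, at which $X$ may branch or have
very negative curvature. We say that $X$ has {\it finite dimension} if the
covering dimensions of its compact subsets are bounded; this agrees with the
usual notion for CAT(1) spaces (see \cite{Kl}). Our result is the following:

\vspace{0.2cm}\noindent
{\bf Theorem} {\it There exist absolute constants $c$ and $\delta_0>0$ with
the following property. Let $X$ be a complete $\delta$-spherical CAT(1) space.
Let $\Gamma$ be a group of isometries of $X$ with finite orbits and without
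fixed point. Then:
\begin{enumerate}
\item For all $x\in X$, there exists $y\in X$ such that
$d(x,y)\geq\pi-c\,\delta^{1/15}$.
\item If $\delta\leq\delta_0$ and $X$ has finite dimension, then $X$ is not
contractible. In particular, every point of $X$ has an opposite.
\end{enumerate}}

\vspace{0.2cm}
As a consequence, the strong centre conjecture holds for finite groups acting
on $\delta_0$-spherical convex subsets of spherical buildings, of any type and
any rank. It holds for all groups if the subset is moreover compact. We do not
prove the conjecture itself: our argument needs both the smallness of $\delta$
and the finiteness of the orbits. The same argument gives a fixed point theorem
for almost convex subsets of the sphere of a Hilbert space
(Theorem~\ref{thHilb}).

The difficulty is the uniformity. The mean of an orbit of $N$ almost
orthogonal unit vectors has length about $N^{-1/2}$, which is far below the
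error made in computing it. One can instead add the points two at a time and
rescale, but this takes $\log_2N$ steps, and in problems of this kind the errors
do accumulate with the number of steps (see \cite{KP}). We index the partial
sums by the random subsets of the orbit, and we let the density of these
subsets vary from $0$ to $1/2$. At density $1/2$, passing to the complement
produces an opposite. We carry this opposite down to the singletons, and we
show that at each density the error can be replaced by its square.

The first section contains the facts on barycentres that we need, and shows
that they are almost linear when $X$ is almost spherical. The second section
makes this property into a definition. In the third section we study
the functions of a random subset of an orbit, and in the fourth one we
construct almost opposite vectors. The main theorem is proved in
Section~\ref{secmain}. The last section deals with Hilbert spaces and gives
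two examples.

In the whole paper, $O(t)$ denotes a real number of absolute value at most
$c't$, where $c'$ is an absolute constant. All measures have finite support,
and $[u]$ denotes the Dirac mass at $u$.

\section{The cone over a CAT(1) space}

We refer to \cite{BH} for the generalities on CAT($\kappa$) spaces.

\subsection{Scalar product and sum}

Let $C(X)$ be the Euclidean cone over $X$. Its elements are written $tx$, with
$t\geq0$ and $x\in X$; its vertex is denoted by $0$. We set
$\ps{sx}{ty}=st\cos d(x,y)$ and $|u|=\ps{u}{u}^{1/2}$. The distance of the cone
is given by
$$
d_C(u,v)^2=|u|^2+|v|^2-2\ps{u}{v}.
$$
By a theorem of Berestovskii, $C(X)$ is a complete CAT(0) space (see
\cite[II.3.14]{BH}). We define $u+v$ as twice the midpoint of $u$ and $v$.
This operation is not associative in general. It has the following properties:
\begin{enumerate}
\item[(a)] there exist $\bar u,\bar v\in\RR^2$ such that $u,v,u+v$ have the
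same scalar products as $\bar u,\bar v,\bar u+\bar v$;
\item[(b)] $\ps{u+v}{w}\geq\ps{u}{w}+\ps{v}{w}$;
\item[(c)] $|\ps{u}{w}-\ps{v}{w}|\leq d_C(u,v)\,|w|$.
\end{enumerate}
Indeed, $u$ and $v$ lie in a flat sector with vertex $0$ or in a line through
$0$, whence (a). The CAT(0) inequality for the distance from $w$ to the midpoint
of $u$ and $v$ is an equality for $w=0$; subtracting this equality gives (b).
Finally, if $|w|=1$ then $\ps{u}{w}=\lim_{t\to\infty}(t-d_C(u,tw))$, whence (c).

\subsection{Barycentres}

Let $\nu$ be a probability measure on $C(X)$. We set
$$
\sigma(\nu)=\Big(\int|u|^2\,d\nu(u)\Big)^{1/2},\qquad
f_\nu(w)=\int\ps{u}{w}\,d\nu(u).
$$
The {\it barycentre} $b(\nu)$ is the unique point $w$ which minimizes
$\int d_C(u,w)^2d\nu(u)$, or equivalently $|w|^2-2f_\nu(w)$ (see \cite{St}).
It commutes with the isometries of $X$. When it is not zero, its direction
maximizes $f_\nu$ on $X$; so it is the metric analogue of the optimal
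one-parameter subgroup of G.~Kempf \cite{Ke}. The following lemma is standard.

\begin{lemm}\label{lembar}
\begin{enumerate}
\item We have $|b(\nu)|^2=f_\nu(b(\nu))$, and $f_\nu(w)\leq\ps{b(\nu)}{w}$ for
all $w\in C(X)$.
\item If $u_1,\dots,u_n$ are fixed, $b(\sum_i t_i[u_i])$ is a continuous
function of the weights $t_i$.
\end{enumerate}
\end{lemm}

\pre
Set $b=b(\nu)$. Comparing $b$ with its multiples, we obtain the equality.
Comparing $b$ with $b+tw$ and using (a) and (b), we obtain
$2t\ps{b}{w}+t^2|w|^2-2tf_\nu(w)\geq0$ for all $t>0$. This gives the inequality.

In particular, $|b|\leq\sigma(\nu)$. If $b'=b(\nu')$, the first assertion
implies that
$$
d_C(b,b')^2\leq(f_\nu-f_{\nu'})(b)-(f_\nu-f_{\nu'})(b').
$$
The second assertion follows.
\carre

\subsection{Barycentres in an almost spherical space}

The proof of the next proposition is an instance of the sampling method of
B.~Maurey (see \cite{Pi1}).

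\begin{prop}\label{proplin}
We assume that $X$ is $\delta$-spherical. For any probability measure $\nu$ on
$C(X)$ and any $w\in C(X)$, we have
$$
\ps{b(\nu)}{w}=f_\nu(w)+O(\delta^{1/5}\sigma(\nu)|w|).
$$
\end{prop}

\pre
Set $\alpha=4\sqrt\delta$. We first claim that
\begin{equation}\label{twopoint}
\ps{u+v}{w}\leq\ps{u}{w}+\ps{v}{w}+\alpha(|u|+|v|)|w|.
\end{equation}
Write $u=sx_1$, $v=tx_2$, $u+v=\ell x_3$; we may assume that $w=x_4\in X$.
Let $v_1,\dots,v_4$ be the unit vectors given by the hypothesis. We have
$\ell\leq s+t$. By (a), the vector $\ell v_3-sv_1-tv_2$ has squared length at
most $\delta(\ell+s+t)^2$. Taking its scalar product with $v_4$, we see that
$\ps{u+v}{w}-\ps{u}{w}-\ps{v}{w}$ is at most $(\sqrt\delta+\delta)(\ell+s+t)$.
The claim follows.

Set $b=b(\nu)$, $\sigma=\sigma(\nu)$ and
$I=\iint\ps{u}{u'}\,d\nu(u)\,d\nu(u')$. Let $n=2^k$ and let $u_1,\dots,u_n$ be
independent random points of law $\nu$. We add them along a complete binary
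tree, and we denote by $m$ the result divided by $n$. Set
$a=\frac1n\sum_i|u_i|$. Then $|m|\leq a$ and $\EE a^2\leq\sigma^2$. Applying (b)
and (\ref{twopoint}) on each of the $k$ levels of the tree, we obtain for all $w$
\begin{equation}\label{tree}
0\leq\ps{m}{w}-\frac1n\sum_i\ps{u_i}{w}\leq k\alpha a|w|.
\end{equation}
We use this with $w=m$, and then with $w=u_1,\dots,u_n$. Since
$|I|\leq\sigma^2$, we get
$$
\EE|m|^2\leq I+(2/n+2k\alpha)\sigma^2.
$$
On the other hand, (\ref{tree}) and Lemma~\ref{lembar} show that
$\EE\ps{m}{b}\geq f_\nu(b)=|b|^2$, and that $|b|^2=\int\ps{b}{u}d\nu(u)\geq I$.
Therefore
$$
\EE\,d_C(m,b)^2\leq\EE|m|^2-|b|^2\leq(2/n+2k\alpha)\sigma^2.
$$
Now, (c) and (\ref{tree}) give
$$
|\ps{b}{w}-f_\nu(w)|\leq\big(k\alpha+\sqrt{2/n+2k\alpha}\,\big)\sigma|w|.
$$
We choose $k$ such that $\delta^{-1/2}\leq n<2\delta^{-1/2}$. The factor in
parentheses is then $O(\delta^{1/4}\log(2/\delta))$, hence $O(\delta^{1/5})$.
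\carre

\section{Almost linear cones}

\noindent{\bf Definition} Let $0<\beta\leq1$. A {\it $\beta$-linear cone} is a
set $C$ with a point $0$, a multiplication by the non negative real numbers,
a symmetric function $\ps{\cdot}{\cdot}:C\times C\to\RR$ such that
$\ps{tu}{v}=t\ps{u}{v}$, and a map $b$ from the probability measures on $C$
to $C$, subject to the following conditions:
\begin{enumerate}
\item the number $|u|^2=\ps{u}{u}$ is zero for $u=0$ and positive otherwise,
and $|\ps{u}{v}|\leq|u||v|$;
\item for all $\nu$ and $w$, we have
$\big|\ps{b(\nu)}{w}-\int\ps{u}{w}\,d\nu(u)\big|\leq\beta\sigma(\nu)|w|$.
\end{enumerate}
Here $\sigma(\nu)$ is defined as above. An automorphism of $C$ is a bijection
which preserves all these data.

\vspace{0.3cm}
By Proposition~\ref{proplin}, if $X$ is $\delta$-spherical and $\delta$ is
small enough, then $C(X)$ is $\beta$-linear with $\beta=O(\delta^{1/5})$.

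Let $C$ be a $\beta$-linear cone. Taking $w=b(\nu)$, we see that
$|b(\nu)|\leq2\sigma(\nu)$. We set $u\oplus v=2\,b(\frac12[u]+\frac12[v])$; in
$C(X)$ this is the previous sum. For $u\in C$, let $j(u)$ denote the function
$\ps{u}{\cdot}$ on the set of unit vectors of $C$. We endow the space of bounded
functions on this set with the supremum norm. Then
\begin{equation}\label{sum}
\|j(u)\|=|u|,\qquad
\|j(u\oplus v)-j(u)-j(v)\|\leq2\beta\max(|u|,|v|).
\end{equation}

The kernel $\ps{\cdot}{\cdot}$ need not be positive definite. The next lemma
shows that it is almost so on the signed measures of bounded total variation.

\begin{lemm}\label{lempos}
Let $\nu_1,\dots,\nu_n$ be probability measures on $C$, let $c_1,\dots,c_n$ be
real numbers and set $a=\sum_i|c_i|$. The measure $\nu=\sum_ic_i\nu_i$ satisfies
$$
\iint\ps{u}{u'}\,d\nu(u)\,d\nu(u')\geq-3\beta a\sum_i|c_i|\sigma(\nu_i)^2.
$$
\end{lemm}

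\pre
For two probability measures $\lambda$ and $\lambda'$, the second condition of
the definition, used twice, gives
$$
\Big|\ps{b(\lambda)}{b(\lambda')}-\iint\ps{u}{u'}\,d\lambda(u)\,d\lambda'(u')\Big|
\leq3\beta\sigma(\lambda)\sigma(\lambda').
$$
Grouping the terms according to the sign of $c_i$, we write
$\nu=a_+\nu_+-a_-\nu_-$, with probability measures $\nu_\pm$ and $a_++a_-=a$.
Set $b_\pm=a_\pm b(\nu_\pm)$. By the first condition,
$|b_+|^2+|b_-|^2-2\ps{b_+}{b_-}\geq0$. So the integral of the lemma is at least
$-3\beta(a_+\sigma(\nu_+)+a_-\sigma(\nu_-))^2$. We conclude by the
Cauchy--Schwarz inequality.
\carre

\section{Random subsets of an orbit}\label{secfield}

In this section and in the next one, $C$ is a $\beta$-linear cone and $\Gamma$
is a group of automorphisms of $C$ {\it whose only fixed point is $0$}. We fix a
unit vector $x\in C$ whose orbit $S=\Gamma x$ is finite. Let $M=2^m$ be the
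largest power of two such that $M^3\beta\leq1$. Thus,
$$
\beta\leq M^{-3},\qquad 1/M\leq2\beta^{1/3}.
$$

\subsection{Levels and couplings}

Let $\Omega$ be the set of subsets of $S$. For $k\geq0$, set $p_k=1/(1+M^k)$.
A {\it random subset of level $k$} contains each element of $S$ with
probability $p_k$, independently. Its law is denoted by $\mu_k$.

A {\it coupling} is a pair $(\omega,\omega')$ of random subsets, of levels $k$
and $k'$, such that the pairs of indicators
$({\bf 1}_{s\in\omega},{\bf 1}_{s\in\omega'})$, for $s\in S$, are independent
and identically distributed. Its law is $\Gamma$-invariant. It is determined by
$k$, $k'$ and the correlation coefficient of the two indicators, which we call
the {\it correlation} of the coupling. The functions of mean zero on a set of
two points form a line. So, if $(\omega,\omega',\omega'')$ is a Markov chain
whose two steps are couplings, then $(\omega,\omega'')$ is a coupling, and
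{\it the correlations multiply}.

We will use three kinds of couplings.
\begin{enumerate}
\item Let $0\leq\theta\leq1$. We keep each coordinate of $\omega$ with
probability $\theta$ and we draw it afresh otherwise. This couples level $k$ with
itself, with correlation $\theta$.
\item At level $0$, we have $p_0=1/2$. Replacing $\omega'$ by its complement in
the previous coupling, we obtain the correlation $-\theta$.
\item We can couple $\omega$ of level $k+1$ and $\omega'$ of level $k$ in such
a way that $\omega\subset\omega'$. The correlation is then
$$
\left(\frac{p_{k+1}(1-p_k)}{(1-p_{k+1})p_k}\right)^{1/2}=M^{-1/2}.
$$
\end{enumerate}
These couplings are classical in the analysis of Boolean functions (see
\cite{OD}, and \cite{Li} for the third one).

\subsection{Fields}

\noindent{\bf Definition} A {\it field} is a $\Gamma$-equivariant map
$U:\Omega\to C$.

\vspace{0.3cm}
A field is always considered at some level $k$. If $\omega$ has level $k$, we set
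$$
\ps{U}{Z}_k=\EE\ps{U(\omega)}{Z(\omega)},\qquad\|U\|_k=\ps{U}{U}_k^{1/2}.
$$
We omit the index when the level is clear. For any coupling, we have
$|\EE\ps{U(\omega)}{Z(\omega')}|\leq\|U\|\,\|Z\|$. Moreover, by (\ref{sum}), the
pointwise sum of two fields satisfies
\begin{equation}\label{fieldsum}
\begin{split}
\EE\ps{(U\oplus V)(\omega)}{Z(\omega')}
={}&\EE\ps{U(\omega)}{Z(\omega')}+\EE\ps{V(\omega)}{Z(\omega')}\\
&+O\big(\beta(\|U\|+\|V\|)\|Z\|\big).
\end{split}
\end{equation}

Let $(\omega,\omega')$ be a coupling and $U$ be a field at the level of
$\omega$. The {\it transport} of $U$ along this coupling is the field $TU$, at
the level of $\omega'$, defined by
$$
TU(\omega')=b\big(\mbox{conditional law of }U(\omega)\mbox{ given }\omega'\big).
$$
We have $\|TU\|\leq2\|U\|$. If $(\omega,\omega',\omega'')$ is a Markov chain,
the definition of a $\beta$-linear cone and the Cauchy--Schwarz inequality give
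\begin{equation}\label{transport}
\big|\EE\ps{TU(\omega')}{Z(\omega'')}-\EE\ps{U(\omega)}{Z(\omega'')}\big|
\leq\beta\|U\|\,\|Z\|.
\end{equation}

\subsection{The correlation function of two fields}

Let $U$ and $Z$ be two fields at level $k$. We set
$$
\rho_{U,Z}(\theta)=\EE\ps{U(\omega)}{Z(\omega')},
$$
where $(\omega,\omega')$ couples level $k$ with itself with correlation
$\theta$. This is symmetric in $U$ and $Z$.

If $C$ were a Hilbert space, the decomposition of W.~Hoeffding (see \cite{Ho},
\cite{OD}) would make $\rho_{U,U}$ a polynomial with non negative coefficients,
and $\rho_{U,U}(\theta)/\theta$ would be almost constant for small $\theta$.
Here the individual terms of this decomposition are out of reach. We only use
the projections attached to at most four blocks of coordinates, to which
Lemma~\ref{lempos} applies.

\begin{prop}\label{proprho}
We assume that $\|U\|_k\leq1$ and $\|Z\|_k\leq1$, and we set $\rho=\rho_{U,Z}$.
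Then:
\begin{enumerate}
\item $M\rho(1/M)=O(1)$;
\item $M^2\rho(1/M^2)=M\rho(1/M)+O(1/M)$;
\item if $k=0$, then $M\rho(-1/M)=-M\rho(1/M)+O(1/M)$.
\end{enumerate}
\end{prop}

\pre
The barycentre of the law of $U(\omega)$ is fixed by $\Gamma$, so it is $0$.
It follows that
\begin{equation}\label{mean}
|\rho(0)|\leq\beta.
\end{equation}

Let us fix a sign. For $\omega\in\Omega$, consider the signed measure
$\lambda_\omega=[U(\omega)]\pm[Z(\omega)]$, and set
$K(\omega,\omega')=\iint\ps{u}{u'}\,d\lambda_\omega(u)\,d\lambda_{\omega'}(u')$.
To a linear operator $P$ on $L^2(\Omega,\mu_k)$, with matrix
$P(\omega,\omega')$, we associate the number
$$
L(P)=\sum_{\omega,\omega'}\mu_k(\omega)P(\omega,\omega')K(\omega,\omega').
$$
If $P$ is the transition operator of the coupling of correlation $\theta$, then
$L(P)$ is equal to
$$
\rho_\pm(\theta)=\rho_{U,U}(\theta)+\rho_{Z,Z}(\theta)\pm2\rho(\theta).
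$$

Let $P$ be an orthogonal projection of the form $\sum_ic_iP_i$, where the $P_i$
are Markov operators which preserve $\mu_k$ and $\sum_i|c_i|=O(1)$. We claim that
\begin{equation}\label{proj}
L(P)\geq-O(\beta).
\end{equation}
Indeed, since $P=P^*P$, we have
$$
L(P)=\sum_{\xi\in\Omega}\mu_k(\xi)\iint\ps{u}{u'}\,d\nu_\xi(u)\,d\nu_\xi(u'),
\qquad\mbox{where}\quad\nu_\xi=\sum_\omega P(\xi,\omega)\lambda_\omega.
$$
We apply Lemma~\ref{lempos} to each $\nu_\xi$ and we average over $\xi$. As the
$P_i$ preserve $\mu_k$, we obtain $L(P)\geq-12\beta(\sum_i|c_i|)^2$.

For $I\subset S$, let $E_I$ denote the conditional expectation with respect to
the coordinates in $I$. We have $E_IE_J=E_{I\cap J}$. Let $q\in\{2,3\}$ and let
$I_0,\dots,I_q$ be disjoint subsets of $S$, with union $I$. The operator
$$
P=E_I\prod_{i=1}^q(1-E_{S-I_i})
=\sum_{J\subset\{1,\dots,q\}}(-1)^{q-|J|}E_{I_0\cup\bigcup_{i\in J}I_i}
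$$
is an orthogonal projection to which (\ref{proj}) applies. Let $\tau,h\geq0$
with $\tau+qh\leq1$. We choose the subsets at random: independently, each element
of $S$ is put in $I_0$ with probability $\tau$ and in each of $I_1,\dots,I_q$
with probability $h$. The mean of $L(P)$ is then the finite difference
$\Delta_h^q\rho_\pm(\tau)$, where $\Delta_hf(\tau)=f(\tau+h)-f(\tau)$. Hence
$$
\Delta_h^q\rho_\pm(\tau)\geq-O(\beta)\qquad(q=2,3).
$$

For $0\leq\theta\leq1$, set
$\eta_\pm(\theta)=\rho_\pm(\theta)-2\rho_\pm(\theta/2)+\rho_\pm(0)$. This is a
second difference, so $\eta_\pm(\theta)\geq-O(\beta)$. With $h=\theta/4$, we have
$$
\eta_\pm(\theta)=4\eta_\pm(\theta/2)+3\Delta_h^3\rho_\pm(0)+\Delta_h^3\rho_\pm(h).
$$
Thus $\eta_\pm(\theta/2)\leq\eta_\pm(\theta)/4+O(\beta)$. Since
$\eta_\pm(1)\leq16$, we deduce that
\begin{equation}\label{eta}
\eta_\pm(2^{-i})=O(4^{-i}+\beta)\qquad\mbox{for all }i\geq0.
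\end{equation}
Now, $\rho=(\rho_+-\rho_-)/4$. By (\ref{mean}) and (\ref{eta}), the numbers
$a_i=2^i\rho(2^{-i})$ satisfy
$$
a_i-a_{i+1}=O(2^{-i}+2^i\beta).
$$
Recall that $|a_0|\leq1$ and $\beta\leq M^{-3}$. Summing over $0\leq i<m$, and
then over $m\leq i<2m$, we obtain the first two assertions.

Let us assume that $k=0$. Let $F_J$ denote the operator which reverses the
coordinates in $J$. It is a Markov operator, it preserves $\mu_0$, and it
commutes with the conditional expectations. We take $q=2$ and $I_0=\emptyset$,
and we set
$$
P'=\tfrac14E_I(1-F_{I_1})(1-F_{I_2}).
$$
Since $E_{S-I_i}(1-F_{I_i})=0$, the operators $P'$ and $P-P'$ are orthogonal
projections. We apply (\ref{proj}) to both, and we average as above with
$\tau=0$ and $h=\theta/2$. The mean of $E_IF_{I_1}$, like that of $E_IF_{I_2}$,
is the operator of correlation $0$; the mean of $E_IF_{I_1}F_{I_2}$ is the
operator of correlation $-\theta$. So we get
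$$
-O(\beta)\leq\tfrac14\big(\rho_\pm(\theta)-2\rho_\pm(0)+\rho_\pm(-\theta)\big)
\leq\eta_\pm(\theta)+O(\beta).
$$
For $\theta=1/M$, this inequality, together with (\ref{mean}) and (\ref{eta}),
shows that $\rho(1/M)+\rho(-1/M)=O(1/M^2)$. This is the third assertion.
\carre

\section{Almost opposite vectors}

We keep the notations of Section~\ref{secfield}. For two fields at level $k$,
we set
$$
\Lambda_k(U,Z)=M\rho_{U,Z}(1/M).
$$
By Proposition~\ref{proprho}, $\Lambda_k(U,Z)=O(\|U\|\,\|Z\|)$. Let $\Pi U$ be
$M$ times the transport of $U$ along the coupling of level $k$ with itself of
correlation $1/M$. By (\ref{transport}),
\begin{equation}\label{Pi1}
\ps{\Pi U}{Z}_k=\Lambda_k(U,Z)+O(\|U\|\,\|Z\|/M).
\end{equation}
Taking $Z=\Pi U$, we see that $\|\Pi U\|=O(\|U\|)$. By (\ref{transport}) again,
$\Lambda_k(\Pi U,Z)$ is equal to $M^2\rho_{U,Z}(1/M^2)$ up to
$M^2\beta\|U\|\,\|Z\|$. So the second assertion of Proposition~\ref{proprho} gives
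\begin{equation}\label{Pi2}
\Lambda_k(\Pi U,Z)=\Lambda_k(U,Z)+O(\|U\|\,\|Z\|/M).
\end{equation}
Thus $\Pi$ is a substitute for the projection onto the functions of degree one.
This way of approaching that projection is familiar in the geometry of Banach
spaces (see \cite{Pi2}).

\defi
A number $t\geq0$ is {\it admissible at level $k$} if, for every field $U$,
there exists a field $W$ such that
\begin{equation}\label{adm}
|\Lambda_k(U,Z)+\ps{W}{Z}_k|\leq t\,\|U\|_k\|Z\|_k\qquad\mbox{for all fields }Z.
\end{equation}
We denote by $t_k$ the infimum of the admissible numbers.

\vspace{0.3cm}
Taking $W=0$, we see that $t_k=O(1)$. In the proofs below, $t$ denotes an
arbitrary number such that $t_k<t\leq t_k+1$. Then any field $W$ which satisfies
(\ref{adm}) has norm $O(\|U\|)$, as one sees by taking $Z=W$. By homogeneity, it
is enough to check (\ref{adm}) for $U$ and $Z$ of norm one.

\subsection{Variation of the level}

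\begin{lemm}\label{lemlevel}
We have $t_0=O(1/M)$, and $t_{k+1}=O(t_k+1/M)$ for all $k\geq0$.
\end{lemm}

\pre
Let $U$ and $Z$ be fields of norm one at level $0$. Set
$U^c(\omega)=U(S-\omega)$ and $W=\Pi U^c$. By (\ref{Pi1}),
$\ps{W}{Z}_0=M\rho_{U,Z}(-1/M)+O(1/M)$. The third assertion of
Proposition~\ref{proprho} now gives $t_0=O(1/M)$.

Let $U$ and $Z$ be fields of norm one at level $k+1$. Consider the coupling
$\omega\subset\omega'$ of levels $k+1$ and $k$. Let $U'$ and $Z'$ be $\sqrt M$
times the transports of $U$ and $Z$ along it. We use (\ref{transport}) twice,
and the fact that the correlations multiply:
\begin{align*}
\|U'\|_k^2&=M\rho_{U,U}(1/M)+O(M\beta),\\
\Lambda_k(U',Z')&=M^2\rho_{U,Z}(1/M^2)+O(M^2\beta).
\end{align*}
By Proposition~\ref{proprho}, $U'$ has norm $O(1)$; so has $Z'$; and
$$
\Lambda_k(U',Z')=\Lambda_{k+1}(U,Z)+O(1/M).
$$
Let $W'$ be a field at level $k$ associated to $U'$ by (\ref{adm}). Then
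$\|W'\|_k=O(1)$ and $\Lambda_k(U',Z')+\ps{W'}{Z'}_k=O(t)$. Let $W$ be $\sqrt M$
times the transport of $W'$ along the reversed coupling $(\omega',\omega)$. It
does not depend on $Z$. By (\ref{transport}), the numbers $\ps{W}{Z}_{k+1}$ and
$\ps{W'}{Z'}_k$ are both equal to
$\sqrt M\,\EE\ps{W'(\omega')}{Z(\omega)}+O(\sqrt M\beta)$. Hence
$$
\Lambda_{k+1}(U,Z)+\ps{W}{Z}_{k+1}=O(t+1/M).
$$
We conclude by letting $t$ tend to $t_k$.
\carre

\subsection{Squaring the error}

Lemma~\ref{lemlevel} loses a constant factor at each level, and the number of
levels that we have to cross is not bounded. The next lemma makes up for this
loss. Its idea is that the error of an approximate opposite is again a field,
and so has an approximate opposite of its own.

\begin{lemm}\label{lemsquare}
We have $t_k\leq t_k^2+O(1/M)$ for all $k\geq0$.
\end{lemm}

\pre
All the fields are at level $k$. Let $U$ be of norm one and let $W$ satisfy
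(\ref{adm}). Set $R=\Pi U\oplus W$. Let $Z$ be any field of norm one. By
(\ref{fieldsum}) and (\ref{Pi1}), we have $|\ps{R}{Z}|\leq t+O(1/M)$. Therefore
$\|R\|\leq t+O(1/M)$. Since $t$ is admissible, there exists a field $W_1$ of norm
$O(1)$, independent of $Z$, such that
$$
|\Lambda_k(R,Z)+\ps{W_1}{Z}|\leq t^2+O(1/M).
$$
On the other hand, (\ref{fieldsum}), (\ref{Pi2}) and (\ref{Pi1}) give
\begin{align*}
\Lambda_k(R,Z)&=\Lambda_k(\Pi U,Z)+\Lambda_k(W,Z)+O(M\beta)\\
&=\Lambda_k(U,Z)+\ps{\Pi W}{Z}+O(1/M).
\end{align*}
Using (\ref{fieldsum}) once more, we obtain
$$
|\Lambda_k(U,Z)+\ps{\Pi W\oplus W_1}{Z}|\leq t^2+O(1/M).
$$
The lemma follows by letting $t$ tend to $t_k$.
\carre

\subsection{Return to the orbit}

\begin{prop}\label{propopp}
Let $C$ be a $\beta$-linear cone and let $\Gamma$ be a group of automorphisms of
$C$ whose only fixed point is $0$. Let $x\in C$ be a unit vector with finite
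orbit. Then there exists a unit vector $y\in C$ such that
$$
\|j(x)+j(y)\|=O(\beta^{1/3}).
$$
\end{prop}

\pre
Let $c_1\geq1$ be an absolute constant which is valid in
Lemmas~\ref{lemlevel} and~\ref{lemsquare}. We may assume that $M$ exceeds any
given absolute constant, because otherwise $y=x$ is suitable. We claim that
$t_k\leq2c_1/M$ for all $k$. This holds for $k=0$. If it holds for $k$,
Lemma~\ref{lemlevel} shows that $t_{k+1}\leq c_1(2c_1+1)/M\leq1/2$. Then
Lemma~\ref{lemsquare} gives $t_{k+1}\leq t_{k+1}/2+c_1/M$. The claim is proved.

Consider the field $U$ defined by $U(\{s\})=s$ for $s\in S$, and $U(\omega)=0$ if
$\omega$ is not a singleton. Set $N=|S|$ and $p=p_k$. We have
$\|U\|_k^2=Np(1-p)^{N-1}$. Let $g_s$ and $h_s$ be the indicator functions of the
events $\omega=\{s\}$ and $s\in\omega$. Let $P$ be the transition operator of the
coupling of correlation $\theta=1/M$. In $L^2(\mu_k)$, the function $g_s-h_s$ has
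norm at most $p\sqrt N$, and $Ph_s=\theta h_s+(1-\theta)p$. So $Pg_s-\theta g_s$
has norm at most $3p\sqrt N$. But
$$
\rho_{U,Z}(\theta)-\theta\ps{U}{Z}_k
=\sum_{s\in S}\EE\big[(Pg_s-\theta g_s)(\omega)\,\ps{s}{Z(\omega)}\big].
$$
Hence $|\Lambda_k(U,Z)-\ps{U}{Z}_k|\leq3MN^{3/2}p\,\|Z\|_k$. Since
$p/\|U\|_k$ tends to $0$ as $k\to\infty$, we can fix $k$ such that this bound is
at most $\|U\|_k\|Z\|_k/M$.

By the claim, there exists a field $W$ of norm $O(\|U\|)$ such that
$\ps{U}{Z}+\ps{W}{Z}=O(\|U\|\,\|Z\|/M)$ for all $Z$. Taking $Z=U\oplus W$ and using
(\ref{fieldsum}), we get $\|U\oplus W\|=O(\|U\|/M)$. By equivariance, every field
$V$ satisfies $\|V\|\geq|V(\{x\})|\,\|U\|$. So the vector $w=W(\{x\})$ satisfies
$|w|=O(1)$ and $|x\oplus w|=O(1/M)$. Now (\ref{sum}) shows that
$\|j(x)+j(w)\|=O(1/M)$. In particular $|w|=1+O(1/M)$, and $y=w/|w|$ is suitable.
\carre

\section{The fixed point theorem}\label{secmain}

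\subsection{Almost symmetric spaces are not contractible}

In this subsection, $X$ is a complete CAT(1) space whose cone is $\beta$-linear.
The map $j$ sends $X$ continuously into the unit sphere of $\ell^\infty(X)$.

\begin{lemm}\label{lemapprox}
Let $Y$ be a compact metric space and $\Phi:Y\to\ell^\infty(X)$ be a continuous
map. We assume that $\dist(\Phi(s),j(X))<r$ for all $s\in Y$, and that
$2r+\beta<1$. Then there exists a continuous map $f:Y\to X$ such that
$\|j(f(s))-\Phi(s)\|\leq3r+2\beta$ for all $s\in Y$.
\end{lemm}

\pre
There exist a finite open cover $(Y_i)$ of $Y$ and points $x_i\in X$ such that
$\|\Phi(s)-j(x_i)\|<r$ for $s\in Y_i$. Let $(\varphi_i)$ be a partition of unity
subordinate to this cover. By Lemma~\ref{lembar}, the map
$g(s)=b(\sum_i\varphi_i(s)[x_i])$ is continuous. It satisfies
$\|j(g(s))-\Phi(s)\|\leq r+\beta$. In particular, $|g(s)|$ differs from $1$ by at
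most $2r+\beta$. We take $f=g/|g|$.
\carre

\begin{prop}\label{proptop}
Let $\beta\leq e\leq1/200$. We assume that $X$ has finite dimension and that, for
all $x\in X$, there exists $y\in X$ such that $\|j(x)+j(y)\|\leq e$. Then $X$ is
not contractible.
\end{prop}

\pre
Let us assume that $X$ is contractible. We construct by induction on $n$ an odd
continuous map $\Phi_n:\Sph^n\to\ell^\infty(X)$ whose values are at distance less
than $7e$ from $j(X)$. For $n=0$, we choose $x\in X$ and we set
$\Phi_0(\pm1)=\pm j(x)$.

Suppose that $\Phi_n$ is given. Lemma~\ref{lemapprox} provides a continuous map
$f_n:\Sph^n\to X$ such that $\|j\circ f_n-\Phi_n\|\leq23e$. Since $X$ is
contractible, $f_n$ extends to a ball of dimension $n+1$. We compose this
extension with $j$, and we attach a collar on which we interpolate linearly
between $j\circ f_n$ and $\Phi_n$. This extends $\Phi_n$ to the upper hemisphere
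of $\Sph^{n+1}$, with values at distance at most $23e$ from $j(X)$. We extend it
to an odd map $\Psi$ on $\Sph^{n+1}$. The values of $\Psi$ have norm at least
$1-23e$, and by assumption they are at distance less than $25e$ from $j(X)$.

It remains to bring this distance back below $7e$. By Lemma~\ref{lemapprox},
there exists a continuous map $g:\Sph^{n+1}\to X$ such that
$\|j\circ g-\Psi\|\leq77e$. The map
$$
\Theta(s)=j(g(s))-j(g(-s))
$$
is odd, and $\|\Theta(s)\|\geq2-200e\geq1$. Let us fix $s$, and choose $y\in X$
such that $\|j(g(-s))+j(y)\|\leq e$. By (\ref{sum}), the vector $u=g(s)\oplus y$
satisfies $\|j(u)-\Theta(s)\|\leq3e$. Then $j(u/|u|)$ is at distance at most $6e$
from $\Theta(s)/\|\Theta(s)\|$. So we can take $\Phi_{n+1}=\Theta/\|\Theta\|$.

For all $n$ and $s$, we have $\|j(f_n(s))-j(f_n(-s))\|\geq2-60e>0$. Let $D$ be the
dimension of $X$ and take $n=2D+1$. The compact set $f_n(\Sph^n)$ has dimension at
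most $D$, so it embeds in $\RR^n$ by the Menger--N\"obeling theorem (see
\cite{HW}). We obtain a continuous map from $\Sph^n$ to $\RR^n$ which identifies
no antipodal points. This contradicts the Borsuk--Ulam theorem.
\carre

\subsection{The main theorem}

We can now prove the statement of the introduction.

\begin{theo}\label{thmain}
There exist absolute constants $c$ and $\delta_0>0$ with the following property.
Let $X$ be a complete $\delta$-spherical CAT(1) space. Let $\Gamma$ be a group of
isometries of $X$ with finite orbits and without fixed point. Then:
\begin{enumerate}
\item For all $x\in X$, there exists $y\in X$ such that
$d(x,y)\geq\pi-c\,\delta^{1/15}$.
\item If $\delta\leq\delta_0$ and $X$ has finite dimension, then $X$ is not
contractible. In particular, every point of $X$ has an opposite.
\end{enumerate}
\end{theo}

\pre
Enlarging $c$, we may assume that $\delta$ is small. By
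Proposition~\ref{proplin}, the cone $C(X)$ is $\beta$-linear with
$\beta=O(\delta^{1/5})$. The only fixed point of $\Gamma$ in $C(X)$ is $0$. So
Proposition~\ref{propopp} associates to each $x\in X$ a point $y\in X$ such that
$\|j(x)+j(y)\|=O(\delta^{1/15})$. By (\ref{sum}), we have
$$
2\cos\big(d(x,y)/2\big)=|x+y|=O(\delta^{1/15}).
$$
This proves the first assertion. If $\delta_0$ is small enough,
Proposition~\ref{proptop} applies with $e=1/200$, and $X$ is not contractible.
Finally, if a point of $X$ had no opposite, the geodesics issued from it would
contract $X$ (see \cite[II.1.4]{BH}).
\carre

\subsection{Convex subsets of spherical buildings}

Let $\Delta$ be a spherical building, viewed as a simplicial complex with its
CAT(1) metric. A subset $\Sigma$ is {\it convex} if it contains the geodesic
between any two of its points which are not opposite. It is {\it completely
reducible} if each of its points has an opposite in $\Sig􏰀ma$.

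\begin{cor}\label{corbuild}
Let $\Sigma$ be a closed convex subset of a spherical building $\Delta$, which is
$\delta_0$-spherical and not completely reducible. Let $\Gamma$ be a group of
automorphisms of $\Delta$ which stabilizes $\Sigma$. If $\Gamma$ is finite, or if
$\Sigma$ is compact, then $\Gamma$ fixes a point of $\Sigma$.
\end{cor}

\pre
The space $\Sigma$ is a complete CAT(1) space of finite dimension, and one of its
points has no opposite. By Theorem~\ref{thmain}, it is enough to show that the
orbits are finite when $\Sigma$ is compact. Any two points of an orbit lie in a
common apartment, and their positions in the model Coxeter complex belong to a
finite set which depends only on the orbit. So the distance takes finitely many
values on the orbit. A subset of a compact space with this property is finite.
\carre

\rem
The constant $\delta_0$ does not depend on the Weyl group or on the thickness of
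$\Delta$. We do not know whether the hypothesis that $\Sigma$ is
$\delta_0$-spherical can be removed. Our proof uses it in an essential way,
through Proposition~\ref{proplin} and Lemma~\ref{lempos}.

\section{Almost convex sets}

\subsection{The case of a Hilbert space}

Let $A$ be a non empty subset of the unit sphere of a real Hilbert space $H$, and
set $K=\RR_{\geq0}A$. We say that $A$ is {\it $\delta$-convex} if
$$
\dist(u+v,K)\leq\delta(|u|+|v|)\qquad\mbox{for all }u,v\in K.
$$
No curvature condition is imposed on $A$. A bounded almost convex subset of $H$
is close to its convex hull, with a bound which is independent of the dimension
(see \cite{CP}). This says nothing about the directions of the short vectors of
the convex hull, which are the ones that matter here.

\begin{theo}\label{thHilb}
Let $\Gamma$ be a finite group of linear isometries of $H$ which stabilizes a
$\delta$-convex set $A$. Then at least one of the following assertions holds:
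\begin{enumerate}
\item there exists a $\Gamma$-fixed unit vector at distance $O(\delta^{1/4})$ from
$A$;
\item for all $x\in A$, the vector $-x$ is at distance $O(\delta^{1/4})$ from $A$.
\end{enumerate}
\end{theo}

\pre
We may assume that $\delta$ is small. Let $\nu$ be a probability measure on $K$,
with mean $m$. We draw $n=2^k$ independent points $u_i$ of law $\nu$, where
$\delta^{-2}\leq n<2\delta^{-2}$. Their average is at expected distance at most
$\delta\sigma(\nu)$ from $m$. Let us add them along a binary tree, replacing each
partial sum by a point of $K$ as allowed by the hypothesis. This shows that their
average is at distance at most $((1+2\delta)^k-1)\frac1n\sum_i|u_i|$ from $K$.
Hence there exists a positive number $\kappa=O(\delta^{3/4})$, independent of
$\nu$, such that
\begin{equation}\label{maurey}
\dist(m,K)\leq\kappa\,\sigma(\nu).
\end{equation}
We may assume that $\kappa\leq1/15$.

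Set $C=\{v\in H:\dist(v,K)\leq2\kappa|v|\}$. Let $\nu$ be a probability measure on
$C$, with mean $m$, and set $\sigma=\sigma(\nu)$. If $|m|\leq15\kappa\sigma$, we set
$b(\nu)=0$. Otherwise, we replace each point $v$ of the support by a point of $K$
at distance at most $3\kappa|v|$, and (\ref{maurey}) gives
$\dist(m,K)<5\kappa\sigma$. Let $Q$ be the closed convex hull of the points of $K$
at distance at most $5\kappa\sigma$ from $m$. We define $b(\nu)$ as the point of
$Q$ nearest to $m$. The norms of the points of $Q$ lie between $2|m|/3$ and
$4|m|/3$. By (\ref{maurey}), these points are at distance at most $4\kappa|m|/3$
from $K$. So $b(\nu)\in C$.

In both cases, $|b(\nu)-m|\leq15\kappa\sigma$. Thus $C$, with the scalar product of
$H$, is a $15\kappa$-linear cone on which $\Gamma$ acts by automorphisms. Its unit
vectors are at distance $O(\kappa)$ from $A$. If $\Gamma$ fixes one of them, the
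first assertion holds. Otherwise, let $x\in A$ and let $y$ be given by
Proposition~\ref{propopp}. By (\ref{sum}), we have $|x\oplus y|=O(\kappa^{1/3})$.
Since $x\oplus y$ is at distance $O(\kappa)$ from $x+y$, the second assertion holds.
\carre

\subsection{Examples}\label{secex}

\noindent{\bf A dilated orthant}

Let $0<\delta\leq1/2$. Let $X$ be the positive orthant of the unit sphere of
$\RR^N$, with its distances multiplied by $1+\delta$. It is a CAT(1) space, and it
is $2\delta$-spherical. The symmetric group permutes the vertices $e_1,\dots,e_N$.
For $x=(x_1,\dots,x_N)\in X$, we have
$$
\cos d(x,e_i)=\cos\big((1+\delta)\arccos x_i\big)\leq-\delta+\pi x_i.
$$
So $\sum_i\cos d(x,e_i)\leq-N\delta+\pi\sqrt N$, which is negative as soon as
$N>\pi^2/\delta^2$. In this case, the radius of $X$ is greater than $\pi/2$ and the
barycentre of the orbit in $C(X)$ is $0$. The fixed point of $X$ is obvious, but
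neither the theorem of \cite{BL} nor the barycentre of this orbit produces it.

\vspace{0.3cm}
\noindent{\bf A subset of $\ell^1$}

Theorem~\ref{thHilb} is false for the $\ell^1$ norm. Our example is a variant of
the classical almost convex sets of \cite{CP}. Let $L\geq1$ and $N\geq2^{L+1}$. Let
$A$ be the set of the probability vectors of $\RR^N$ such that, for
$i=1,\dots,L$, the sum of the $2^i$ largest coordinates is at least $i/L$. This set
is stable under the symmetric group.

In a convex combination of two points of $A$, the sum of the $2^i$ largest
coordinates is at least $(i-1)/L$. Let us transfer a mass $1/L$ from the smallest
coordinates to the largest one, or all the available mass if there is less. We
obtain a point of $A$. So $A$ is $(2/L)$-convex for the $\ell^1$ norm. However,
each point of $A$ has at most $2^L$ non zero coordinates, so it is at distance at
least $1$ from both fixed unit vectors. Moreover, $\|x+y\|_1=2$ for all
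$x,y\in A$.

\end{document}
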